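\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{algorithm,algpseudocode}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\sig}{\mathsf{sig}}
\newcommand{\exc}{\mathsf{exc}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\KL}{\mathsf{KL}}
\allowdisplaybreaks

\title{The Optimal Rate for Approximating the Empirical Process by a Kiefer Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koml\'os, Major and Tusn\'ady [Z.\ Wahrsch.\ Verw.\ Gebiete, 1975] coupled the first $n$ empirical distribution functions of a uniform sample with a Kiefer process so that the unnormalized error is $O(\log^2 n)$. The best known lower bound was $\Omega(\log n)$. We improve both bounds and show that the optimal error is $\Theta(\log^{3/2} n)$, with high probability and almost surely. The same rate is optimal for the empirical process of $n$ uniform points in the square, where the previous upper bound was the $O(\log^2 n)$ of Tusn\'ady [Period.\ Math.\ Hungar., 1977]. Our coupling is modeled on the random walk with which Jiang and Reis [SOSA, 2022] bound hereditary discrepancy.
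\end{abstract}

\section{Introduction}

Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. A \emph{Kiefer process} is a continuous centered Gaussian process $K(t,y)$, for $t\ge0$ and $y\in[0,1]$, with covariance $\min(t,t')(\min(y,y')-yy')$. The \emph{error} of a coupling of $(U_i)$ and $K$ up to time $n$ is
\[
\err_n:=\max_{k\le n}\ \sup_{y\in[0,1]}\Big|\sum_{i\le k}\big(\one[U_i\le y]-y\big)-K(k,y)\Big| .
\]

Kiefer~\cite{k72} constructed a coupling with error $O(n^{1/3}\log^{2/3}n)$, and Koml\'os, Major and Tusn\'ady~\cite{kmt75} reduced this to $O(\log^2n)$; a detailed proof is in~\cite{cl98}. For the single time $k=n$ they obtained $O(\log n)$, which cannot be improved (see~\cite[Section 4.4]{cr81}). This leaves the problem of finding the optimal order of $\err_n$ between $\log n$ and $\log^2 n$. To our knowledge neither exponent has been improved since. We show that the answer lies halfway.

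\begin{theorem}\label{thm:upper}
For every $n\ge2$ there is a coupling with $\err_n\le O(\log^{3/2}n)$ with probability $1-O(n^{-2})$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that every coupling has $\err_n\ge c\log^{3/2}n$ with probability $1-O(n^{-1/4})$.
\end{theorem}

These bounds also determine the almost sure rate.

\begin{corollary}
Some coupling of the whole sequence $(U_i)$ with $K$ has $\err_n=O(\log^{3/2}n)$ almost surely. Every coupling has $\liminf_n \err_n/\log^{3/2}n\ge c$ almost surely.
\end{corollary}

For the first claim, concatenate independent couplings from Theorem~\ref{thm:upper} on blocks of lengths $2^{2^j}$. If $n$ lies in block $j$, then $\log n=\Theta(2^j)$, and the Borel--Cantelli lemma gives $\err_n=O(\sum_{i\le j}2^{3i/2})$. For the second, apply the same lemma along the powers of two and use that $\err_n$ is nondecreasing.

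\paragraph{The bivariate empirical process.}
Let $F_n$ be the empirical distribution function of $n$ independent uniform points in $[0,1]^2$. Let $W$ be a \emph{pinned Brownian sheet}, the continuous centered Gaussian process with covariance $\min(x,x')\min(y,y')-xx'yy'$. Tusn\'ady~\cite{t77} coupled the two with error $O(\log^2n)$, and the one-dimensional marginals force error $\Omega(\log n)$. Our proofs close this gap too.

\begin{theorem}\label{thm:bivariate}
Theorems~\ref{thm:upper} and~\ref{thm:lower} hold for couplings of $F_n$ and $W$, with $\err_n$ replaced by $\sup_{x,y}|n(F_n(x,y)-xy)-\sqrt n\,W(x,y)|$.
\end{theorem}

\paragraph{Related lower bounds.}
Beck~\cite{b85} brought discrepancy methods to such coupling problems. The recent preprint~\cite{pos26} proves a lower bound of order $\log^{d-3/2}n$ for an integrated error in dimension $d$. Our exponent $3/2$ agrees with the one that Wei~\cite{wei26} established for the combinatorial discrepancy of rectangles, extended to all dimensions in~\cite{wen26}. Those theorems concern signs on a fixed point set, whereas in a coupling the points themselves may depend on the Gaussian process. We do not use them.

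\paragraph{Overview of the proofs.}
Jiang and Reis~\cite{jr22}, building on Bansal~\cite{b10}, round a semidefinite program by a random walk that lasts $O(\log n)$ epochs. In each step they choose a covariance that gives all $m$ rows variance at most $\lambda^2$ per unit time. They then apply one martingale inequality to the entire walk. The result is $\lambda\sqrt{\log m\log n}$, where adding up the epochs separately would give $\lambda\sqrt{\log m}\,\log n$.

We use this scheme to build a coupling. The sample points perform independent Brownian motions, so the empirical process is driven by Gaussian noise with a random covariance. At each moment we rotate this noise to follow the noise that drives the Kiefer process. The rows are $\mathrm{poly}(n)$ rectangles, and the epochs are $O(\log n)$ time scales. Lemma~\ref{lem:step} finds a rotation with $\lambda^2=O(\log n)$. The single martingale then gives $\log^{3/2}n$, where separate epochs would give $\log^2n$.

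For the lower bound we construct a probability distribution on the rows under which the average error is large. The sample is skewed and the Gaussian process is not, which forces an error of constant size at each of $\Theta(\log^2n)$ dyadic shapes of rectangles. We tilt the distribution by $\Theta(1/\sqrt{\log n})$ toward each of these errors. An entropy bound shows that tilts of this size do not make it degenerate. The distribution plays the role of the Riesz products in~\cite{h81,wen26}. It is built by filling in tables with given margins, as in Tusn\'ady's coupling~\cite{t77}.

\paragraph{Notation and preliminaries.}
We assume that $n$ is large and write $L:=\log n$. All implied constants are absolute. For functions, $\|\cdot\|$ is the $L^2$ norm.

We treat two models at once. In both, $P_i=(Z_i,U_i)$ for $i\in[n]$, and all $2n$ coordinates are independent. In the \emph{sequential model}, $Z_i$ is uniform on $[\frac{i-1}n,\frac in]$, and $\Pi$ is the orthogonal projection of $L^2([0,1]^2)$ onto the functions of the first variable. In the \emph{bivariate model}, $Z_i$ is uniform on $[0,1]$, and $\Pi$ projects onto the constants. In either case the average of the laws of the $P_i$ is Lebesgue measure. Let $\Gamma$ be white noise with $\E\,\Gamma(f)^2=n\|f\|^2$, and put
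\[
X(f):=\sum_{i=1}^n f(P_i)-n\int f,\qquad G(f):=\Gamma(f-\Pi f).
\]
We identify sets with their indicators and write $\|\xi\|_\square:=\sup_{x,y}|\xi([0,x]\times[0,y])|$. Then $G([0,x]\times[0,y])$ is $K(nx,y)$ in the sequential model and $\sqrt n\,W(x,y)$ in the bivariate model.

\begin{lemma}\label{lem:typical}
With probability $1-O(n^{-2})$, every axis-parallel rectangle $R\subseteq[0,1]^2$ satisfies $|\xi(R)|\le O(L)\cdot(1+\sqrt{n|R|})$ for $\xi\in\{X,\Gamma,G\}$.
\end{lemma}

\begin{proof}
For $X$ and $\Gamma$ on rectangles with corners in $\frac1n\mathbb Z^2$, use Bernstein's inequality, the Gaussian tail bound and a union bound. Any other rectangle differs from one of these by at most four rectangles, each inside a grid strip of width $1/n$. Except with probability $n^{-4}$, a given strip holds $O(L)$ points and $\Gamma$ is $O(L)$ on all its subrectangles. The latter holds because the supremum of a standard Brownian sheet has Gaussian tails. The bound for $G$ follows from the one for $\Gamma$.
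\end{proof}

Let $\Ev$ be the event that these bounds hold for $X$ and $G$. In the sequential model, $\err_n\le\|X-G\|_\square\le\err_n+O(L)$ on $\Ev$. In the bivariate model the error equals $\|X-G\|_\square$. It therefore suffices to study $\|X-G\|_\square$. We use three published results.

\begin{theorem}[Continuous form of Freedman's inequality, {\cite[Chapter IV]{ry99}}]\label{thm:freedman}
A continuous martingale $M$ with $M_0=0$ satisfies $\Pr[|M_t|\ge a\text{ and }\langle M\rangle_t\le v]\le2e^{-a^2/(2v)}$ for all $a,v>0$.
\end{theorem}

\begin{theorem}[Talagrand's inequality, in the form that follows from~\cite{kr05}]\label{thm:talagrand}
Let $Y_1,\dots,Y_n$ be independent centered vectors in a Euclidean space. Suppose that $\|Y_i\|\le b$, and that $\sum_i\E\langle Y_i,g\rangle^2\le v$ for all unit vectors $g$. Then for $s\ge1$, with probability at least $1-e^{-s}$,
\[
\Big\|\sum_iY_i\Big\|\le O\Big(\big(\textstyle\sum_i\E\|Y_i\|^2\big)^{1/2}+\sqrt{vs}+bs\Big).
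\]
\end{theorem}

\begin{theorem}[\cite{kmt75}]\label{thm:kmt}
Independent uniform variables $Z_1,\dots,Z_n$ can be coupled with a Brownian bridge $W_0$ so that $\sup_x|\sum_i(\one[Z_i\le x]-x)-\sqrt n\,W_0(x)|\le O(L)$ with probability $1-O(n^{-2})$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:upper}}

\subsection{The Coupling}

Theorem~\ref{thm:upper} and the upper bound in Theorem~\ref{thm:bivariate} are contained in the next lemma.

\begin{lemma}\label{lem:coupling}
In both models there is a coupling with $\|X-G\|_\square\le O(L^{3/2})$ with probability $1-O(n^{-2})$.
\end{lemma}

Choose $J$ with $n\le2^J<2n$, and call $(x,y)\in[0,1]^2$ a \emph{grid point} if $x,y\in2^{-J}\mathbb Z$. Let $\V\subset L^2([0,1]^2)$ be spanned by the products $a(z)k(u)$, where $a$ is constant on dyadic intervals of length $2^{-J}$ and $k$ is a real trigonometric polynomial with mean zero and degree at most $n^{10}$. For $f\in\V$, let $f_t$ be its heat flow in $u$, which multiplies frequency $m$ by $e^{-2\pi^2m^2t}$.

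For a grid point $(x,y)$, let $f^{x,y}$ be the projection of $\one_{[0,x]}\otimes(\one_{[0,y]}-y)$ onto $\V$. Given the points $P_1,\dots,P_n$, define $S:\V\to\R^n$ by $Sh:=(h(P_i))_{i\in[n]}$. The following lemma takes the place of the semidefinite program in~\cite{jr22}. We prove it in Section~\ref{sec:step}.

\begin{lemma}\label{lem:step}
There is a linear map $T:\V\to\V$, Borel measurable in $t>0$ and $P_1,\dots,P_n$, with $T^\top T=S^\top S/n$ and the following property. For every $t$ and every grid point $(x,y)$, with probability at least $1-n^{-30}$,
\[
n\,\|(T-I)\,\partial_uf^{x,y}_t\|^2\le O(L)\cdot(1+1/t).
\]
\end{lemma}

Since $T^\top T=S^\top S/n$, the rule $O(Th):=Sh/\sqrt n$ defines an isometry $O$ from the range of $T$ into $\R^n$. We extend it by zero on the orthogonal complement. Algorithm~\ref{alg:coupling} uses $O$ to convert the noise that moves the points into a Brownian motion in $\V$.

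\begin{algorithm}[ht]
\caption{\textsc{HeatFlowCoupling}}\label{alg:coupling}
\begin{algorithmic}[1]
\State Sample the points $(Z_i,U_i(0))$ from the model
\State Sample independent standard Brownian motions $B$ in $\R^n$ and $B'$ in $\V$
\For{$s$ running continuously from $0$ to $L$}
\State $U_i(s)\gets U_i(0)+B_i(s)\bmod1$ for all $i$
\State Let $S_s,T_s,O_s$ be the maps for the points $(Z_i,U_i(s))$ and $t=L-s$
\State $d\beta_s\gets O_s^\top dB_s+(I-O_s^\top O_s)\,dB'_s$
\EndFor
\State Sample an independent standard Gaussian vector $\zeta\in\V$
\State \textbf{Return} $P_i=(Z_i,U_i(L))$ and $\Gamma(f)=\sqrt n\big(\langle f_L,\zeta\rangle+\int_0^L\langle\partial_uf_{L-s},d\beta_s\rangle\big)$ for $f\in\V$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
We begin with the marginals. At every time $s$ the points have the law of the model. As $O_s^\top O_s$ is a projection, L\'evy's characterization shows that $\beta$ is a standard Brownian motion, independent of the $Z_i$. Since $\|f_L\|^2+\int_0^L\|\partial_uf_t\|^2dt=\|f\|^2$, the returned $\Gamma$ is white noise restricted to $\V$.

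We extend $\Gamma$ to $\V^\perp$ with fresh randomness. In the bivariate model we first choose the bridge $\Gamma((\one_{[0,x]}-x)\otimes1)/\sqrt n$ by applying Theorem~\ref{thm:kmt} to the $Z_i$. This is allowed because these functions lie in $\V^\perp$ and $\Gamma|_\V$ is independent of the $Z_i$.

Fix a grid point and let $f=f^{x,y}$. We have $\langle S_sh,dB_s\rangle=\sqrt n\,\langle T_sh,d\beta_s\rangle$ for all $h\in\V$. It\^o's formula for $f_{L-s}(Z_i,U_i(s))$ therefore gives
\[
X(f)-\Gamma(f)=\sum_if_L(Z_i,U_i(0))-\sqrt n\,\langle f_L,\zeta\rangle+\sqrt n\int_0^L\langle(T_s-I)\partial_uf_{L-s},d\beta_s\rangle .
\]
As $\|f_L\|_\infty\le O(n^{-19})$, the first two terms are $O(1)$ except with probability $n^{-8}$.

The last term is a martingale whose quadratic variation grows at rate $n\|(T_s-I)\partial_uf_t\|^2$, where $t=L-s$. This rate never exceeds $4n\|\partial_uf_t\|_\infty^2\le O(n^{21})$, so the times $t\le n^{-21}$ contribute $O(1)$. The times at which the bound of Lemma~\ref{lem:step} fails contribute $O(Ln^{-9})$ in expectation. By Markov's inequality they contribute at most $1$, except with probability $n^{-8}$. The remaining times contribute
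\[
\int_{n^{-21}}^LO(L)(1+1/t)\,dt=O(L^2).
\]
By Theorem~\ref{thm:freedman}, $|X(f)-\Gamma(f)|\le O(L^{3/2})$ except with probability $O(n^{-8})$.

The function $f^*:=\one_{[0,x]}\otimes(\one_{[0,y]}-y)$ satisfies $\|f^*-f\|^2\le n^{-10}$. By Chebyshev's inequality the same bound holds for $f^*$. Finally, $(X-G)([0,x]\times[0,y])$ differs from $X(f^*)-\Gamma(f^*)$ by $y\cdot(X-G)([0,x]\times[0,1])$. This is at most $1$ in absolute value in the sequential model, and is $O(L)$ for all $x$ by Theorem~\ref{thm:kmt} in the bivariate model. A union bound handles the $O(n^2)$ grid points, and Lemma~\ref{lem:typical} passes to all $(x,y)$ at an additional cost of $O(L)$.
\end{proof}

\subsection{Bounding the Variance of a Step}\label{sec:step}

We first reduce the choice of $T$ to a linear problem. The proof adapts the interpolation with which Peyre~\cite{p18} compares the Wasserstein distance to a negative Sobolev norm. Comparing covariances along a martingale is also the approach of~\cite{emz20} to the central limit theorem.

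\begin{lemma}\label{lem:root}
Let $C\succeq0$, and let $\Lambda$ satisfy $\Lambda+\Lambda^\top=C-I$. There is a matrix $T$, Borel measurable in $\Lambda$, with $T^\top T=C$ and $\|(T-I)h\|\le2\|\Lambda h\|$ for every $h$.
\end{lemma}

\begin{proof}
Solve $\frac{d}{ds}T_s=(T_s^\top)^{-1}\Lambda$ with $T_0=I$. Then $\frac d{ds}T_s^\top T_s=C-I$, so $T_s^\top T_s=(1-s)I+sC\succeq(1-s)I$. Hence the solution exists on $[0,1)$ and $\|\frac d{ds}T_sh\|\le(1-s)^{-1/2}\|\Lambda h\|$. Integrating this bound shows that $T:=\lim_{s\to1}T_s$ exists and has the stated properties.
\end{proof}

The second ingredient is a dyadic paraproduct estimate. Let $E_a$ denote averaging over dyadic intervals of length $2^{-a}$, with $E_a:=0$ for $a<0$. Put $D_a:=E_a-E_{a-1}$ and $d_a:=D_a\one_{[0,x]}$. Choose a chain $I_0\supset I_1\supset\cdots$ of closed dyadic intervals that contain $x$, with $|I_a|=2^{-a}$, and let $I_{-1}:=I_0$. Then $|d_a|\le\one_{I_{a-1}}$.

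\begin{lemma}\label{lem:para}
For all integers $a_0,k$ and all $g\in L^2[0,1]$, we have $\|\sum_{a=0}^{a_0}d_a\cdot E_{a+k}g\|\le O(\|g\|)$.
\end{lemma}

\begin{proof}
The sum equals $\sum_bm_b\cdot D_bg$, where $m_b$ is the sum of the $d_a$ with $b-k\le a\le a_0$. This sum telescopes, so $|m_b|\le1$. Each $m_b$ is constant on every dyadic interval that does not belong to the chain. The Haar functions of those intervals are therefore just multiplied by scalars in $[-1,1]$. The constant term of $g$ contributes at most $\|g\|$. If $g_a$ is the normalized Haar coefficient of $g$ at $I_a$, the remaining terms are bounded pointwise by $\sum_a|g_a|2^{a/2}\one_{I_a}$. The squared norm of this function is $\sum_{a,a'}|g_ag_{a'}|2^{-|a-a'|/2}\le O(\|g\|^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $q:=\lceil t^{-1/2}\rceil$. For $j\ge0$, let \emph{band} $j$ consist of the frequencies $jq<|m|\le(j+1)q$. We assign \emph{level} $a+j$ to the product of a function in the range of $D_a$ and a function in band $j$. Let $\Pi_l$ be the projection of $\V$ onto the span of the products of level $l$, and define
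\[
\widetilde\Pi_l:=\tfrac12\Pi_l+\sum_{l'<l}\Pi_{l'},\qquad C:=S^\top S/n,\qquad \Lambda:=\sum_l\widetilde\Pi_l(C-I)\Pi_l .
\]
Then $\Lambda+\Lambda^\top=C-I$, and we take $T$ from Lemma~\ref{lem:root}.

The function $\partial_uf_t^{x,y}$ is $\one_{[0,x]}$ times a function of $u$ whose Fourier coefficients are at most $2e^{-2\pi^2m^2t}$ in modulus. Its part in band $j$ can thus be written as $4^{1-j}q\cdot h$, where
\[
h=\one_{[0,x]}\otimes k,\qquad \|k\|_\infty\le1,\qquad\|k\|^2\le1/q .
\]
There are at most $n^{10}$ bands, and $q^2\le2(1+1/t)$. So it is enough to show that, except with probability $n^{-40}$,
\begin{equation}\label{eq:band}
\sqrt n\,\|(T-I)h\|\le O(2^{j/2}\sqrt L).
\end{equation}

Let $a_0$ be the largest integer $a\ge0$ with $2^aqL\le n$, or $-1$ if there is none. Split $h=h'+h''$, where $h':=\sum_{a=0}^{a_0}d_a\otimes k$. We have $|h''|\le1$ and $\|h''\|^2\le2^{-a_0}/q\le2L/n$. A Chernoff bound gives $\|Sh''\|^2\le O(L)$ except with probability $n^{-41}$. In that case
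\[
\sqrt n\,\|(T-I)h''\|\le\|Sh''\|+\sqrt n\,\|h''\|\le O(\sqrt L).
\]

For $h'$ we may assume $a_0\ge0$. Let $\kappa_p\in\V$ represent evaluation at $p=(z,u)$. Then
\[
n\Lambda h'=\sum_{i=1}^n\big(v(P_i)-\E\,v(P_i)\big),\qquad v(p):=k(u)\sum_{a=0}^{a_0}d_a(z)\,\widetilde\Pi_{a+j}\kappa_p .
\]
Summing over the bands gives $\|\widetilde\Pi_l\kappa_p\|^2\le\sum_{j'\le l}2q\cdot2^{l-j'}\le4q2^l$. As the $I_a$ are nested,
\[
\|v(p)\|^2\le O(2^jq)\cdot k(u)^2\sum_{a=0}^{a_0}2^a\one_{I_{a-1}}(z).
\]
It follows that $\sup_p\|v(p)\|^2\le O(2^jn/L)$ and $\int\|v\|^2\le O(2^jL)$.

For $g\in\V$ we have $|\langle v(p),g\rangle|\le|\sum_ad_a(z)(\widetilde\Pi_{a+j}g)(p)|$. On a fixed frequency in band $j'$, the operator $\widetilde\Pi_{a+j}$ acts as $\frac12(E_{a+j-j'}+E_{a+j-j'-1})$. Parseval's identity in $u$ and Lemma~\ref{lem:para} now give $\int\langle v,g\rangle^2\le O(\|g\|^2)$. By Theorem~\ref{thm:talagrand} with $s=41L$, except with probability $n^{-41}$,
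\[
n\|\Lambda h'\|\le O\Big(2^{j/2}\sqrt{nL}+\sqrt{nL}+2^{j/2}\sqrt{n/L}\cdot L\Big)=O(2^{j/2}\sqrt{nL}).
\]
Together with Lemma~\ref{lem:root}, this proves~\eqref{eq:band}.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

Fix any coupling of $X$ and $G$, in either model. In the sequential model we may assume that $n$ is a power of two, since $\err_n$ is nondecreasing.

\subsection{The Weights}

\paragraph{Scales.}
Set
\[
\ell:=\lceil\log_2L\rceil,\qquad b:=2^\ell,\qquad A:=b^{20},\qquad Q:=A^2b .
\]
Let $r$ be the largest integer with $Q^r\le n^{1/1000}$. Then $r\ell=\Theta(L)$ and $r\ell\le L$. The size of a tilt will be $\theta:=1/(30\sqrt{r\ell})$.

Let $N_0$ be the power of two for which $m:=n/N_0^2$ lies in $[n^{1/100},4n^{1/100})$. For $0\le i\le r$, let $\I_i$ be the partition of $[0,1]$ into $N_0Q^i$ equal intervals. Their length is at least $n^{-1/2}$. An \emph{$(i,j)$-cell} is a product of intervals from $\I_i$ and $\I_j$. Its expected number of points is $N_{ij}:=mQ^{-i-j}\ge n^{1/125}$.

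For $1\le i\le r$, cut each $I\in\I_{i-1}$ into $A$ equal \emph{segments}. The \emph{nodes} of $I$ are the intervals obtained by halving a segment $0,1,\dots,\ell-1$ times. The \emph{leaves} are those obtained by halving it $\ell$ times. Each point of $I$ lies in $\ell$ nodes, and each leaf consists of $A$ intervals of $\I_i$.

\paragraph{Test functions.}
A probability density $\mu$ on $I$ is \emph{admissible} if it is positive, is constant on leaves, and gives each segment mass $1/A$. An example is the uniform density $\lambda_I$. For a node or leaf $\sigma$, let $\sigma^+$ be its right half and let $p_\sigma:=\mu(\sigma^+)/\mu(\sigma)$. For nodes $\sigma$, the functions $h_\sigma:=\one_{\sigma^+}-p_\sigma\one_\sigma$ have mean zero and are orthogonal in $L^2(\mu)$. Define
\[
\psi_\sigma(z):=\frac1{\mu(\sigma)}\int_z^1h_\sigma\mu,\qquad
\psi_I(z):=\int_z^1(\mu-\lambda_I),\qquad
s_\sigma:=\frac1{|\sigma|}\int\psi_\sigma^3 .
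\]
For $f$ supported in $I$, let $\bar f$ be its average over the intervals of $\I_i$, and let $f^\circ:=f-(\int f\lambda_I)\one_I$. Put $\chi_\sigma:=(\bar\psi_\sigma)^\circ$.

The function $\psi_\sigma$ is supported in $\sigma$, unimodal and linear on leaves, with values in $[0,1]$. Thus $|\psi_\sigma-\bar\psi_\sigma|\le1/A$. The function $\psi_I$ vanishes at the endpoints of all segments and has variation at most $2/A$ on each segment. Both functions have mean at most $1/A$ in absolute value over $I$. All the test functions above have total variation $\TV=O(1)$, where we extend functions by zero to $\R$.

Let $\|f\|_*$ be the infimum of $\sum_k\TV(f_k)\sqrt{|I_k|}$ over finite decompositions $f=\sum_kf_k$, with $f_k$ supported in an interval $I_k$ of length at least $n^{-1/2}$. Writing each function as a signed mixture of indicators of intervals gives
\begin{align}
|(X-G)(f\otimes f')|&\le\TV(f)\,\TV(f')\,\|X-G\|_\square,\label{eq:tv}\\
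|X(f\otimes f')|,\ |G(f\otimes f')|&\le O(L\sqrt n)\,\|f\|_*\|f'\|_*\qquad\text{on }\Ev.\label{eq:star}
\end{align}
We also have
\begin{equation}\label{eq:norms}
\begin{gathered}
\|\psi_\sigma\|_*,\ \|\bar\psi_\sigma\|_*,\ \|\chi_\sigma\|_*\le O(\sqrt{|\sigma|}),\qquad
\|\psi_\sigma-\bar\psi_\sigma\|_*\le O(\sqrt{|\sigma|/A}),\\
\|\psi_I^\circ\|_*,\ \|(\bar\psi_I)^\circ\|_*\le O(\sqrt{|I|/A}).
\end{gathered}
\end{equation}
For the second bound, split the function along $\I_i$. For the third, split $\psi_I$ along the segments. A subtracted mean is treated as a separate piece.

These functions depend stably on $\mu$. Suppose that $\mu$ is replaced by an admissible density within a factor $e^{\pm\rho}$ of it, where $\rho\le1$. Then $h_\sigma$ and $s_\sigma$ change by $O(\rho)$. The derivatives of $\psi_\sigma$ and $\psi_I$ change pointwise by $O(\rho)\one_\sigma\mu/\mu(\sigma)$ and $O(\rho)\mu$. Hence \emph{the change in each function in~\eqref{eq:norms} satisfies the same bound, multiplied by $O(\rho)$}.

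\paragraph{The recursion.}
From a field $\xi\in\{X,G\}$ we build positive probability densities $w_{ij}$ on the square, for $0\le i,j\le r$, starting with $w_{i0}=w_{0j}=1$. Each $w_{ij}$ is constant on $(i,j)$-cells. It has the following properties when $i\ge1$, and the symmetric ones in the second variable when $j\ge1$.
\begin{itemize}
\item[(a)] Averaging $w_{ij}$ over $\I_{i-1}$ in the first variable gives $w_{i-1,j}$.
\item[(b)] On each $I\in\I_{i-1}$, every slice $w_{ij}(\cdot,u)$ is a multiple of an admissible density.
\end{itemize}

A \emph{frame of type $(i,j)$}, for $1\le i,j\le r$, is an $(i-1,j-1)$-cell $\Omega=I\times J$. By induction there are a mass $w_\Omega$ and admissible densities $\mu$ on $I$ and $\nu$ on $J$ such that, on $\Omega$,
\[
w_{i-1,j-1}=w_\Omega\,\lambda_I\otimes\lambda_J,\qquad w_{i,j-1}=w_\Omega\,\mu\otimes\lambda_J,\qquad w_{i-1,j}=w_\Omega\,\lambda_I\otimes\nu .
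\]
We use $\mu$ and $\nu$ to define the test functions of this frame. From now on, $R=\sigma\times\tau$ ranges over the products of a node of $I$ and a node of $J$. Put
\[
n_R:=n|R|,\quad w_R:=w_\Omega\,\mu(\sigma)\nu(\tau),\quad
g_R:=\frac{\xi(\chi_\sigma\otimes\chi_\tau)}{\sqrt{n_R}},\quad \varphi_R:=\min(g_R^2,L^{1/4}),
\]
and define $w_{ij}$ on $\Omega$ by
\begin{equation}\label{eq:weights}
w_{ij}:=w_\Omega\,(\mu\otimes\nu)(1+\Delta_\Omega),\qquad\Delta_\Omega:=\theta\sum_R\varphi_R\,h_\sigma\otimes h_\tau .
\end{equation}
This is positive because $|\Delta_\Omega|\le\theta\ell^2L^{1/4}=o(1)$. Properties (a) and (b) hold because $h_\sigma\mu$ is constant on leaves and has integral zero on every segment. Within each type,
\begin{equation}\label{eq:mass}
\sum_\Omega w_\Omega=1,\qquad\sum_Rw_R=\ell^2 .
\end{equation}

\paragraph{The statistic.}
Let $\omega_R:=\psi_\sigma\otimes\psi_\tau-\bar\psi_\sigma\otimes\bar\psi_\tau$. It has integral zero on every $(i,j)$-cell. Summing over all frames of all types, define
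\begin{gather*}
F(\xi):=\sum_\Omega w_\Omega\,\xi(\psi_I^\circ\otimes\psi_J^\circ)+\theta\sum_Rw_R\,\varphi_R\,\xi(\omega_R)+\frac\theta3\sum_Rw_R\sqrt{n_R}\,g_R^3,\\
\sig(\xi):=\theta\sum_Rw_R\,s_\sigma s_\tau,\qquad\exc(\xi):=\theta\sum_Rw_R\,(g_R^2-\varphi_R).
\end{gather*}
All weights and test functions here are built from $\xi$ itself. The next three lemmas show that $F$ is essentially Lipschitz, and that it nevertheless separates $X$ from $G$.

\begin{lemma}\label{lem:compare}
If $\Ev$ holds and $\|X-G\|_\square\le L^{3/2}$, then $\sig(X)=\sig(G)+o(1)$ and
\[
F(X)-F(G)\le2\|X-G\|_\square+O(L^{3/2})\cdot\exc(G)+o(1).
\]
\end{lemma}

\begin{lemma}\label{lem:gauss}
With probability $1-O(n^{-1/4})$, we have $F(G)=o(1)$, $\exc(G)\le L^{-2}$ and $\sig(G)\ge c_1L^{3/2}$, where $c_1>0$ is a constant.
\end{lemma}

\begin{lemma}\label{lem:sample}
With probability $1-O(n^{-1/4})$, we have $F(X)=\frac13\sig(X)+o(1)$.
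\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower} and of the lower bound in Theorem~\ref{thm:bivariate}]
Under any coupling, $\Ev$ and the events of Lemmas~\ref{lem:gauss} and~\ref{lem:sample} hold together with probability $1-O(n^{-1/4})$. On their intersection, either $\|X-G\|_\square>L^{3/2}$, or Lemma~\ref{lem:compare} gives $2\|X-G\|_\square\ge\frac13c_1L^{3/2}-o(1)$.
\end{proof}

\subsection{Comparing the Two Fields}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Write $e:=X-G$ and $\delta:=L^{3/2}$. Quantities built from $X$ carry a superscript $X$, and unmarked ones are built from $G$.

We first show that the two sets of weights are close. Let $\rho_{ij}:=\max|\log(w^X_{ij}/w_{ij})|$. We claim that
\begin{equation}\label{eq:rho}
\rho_{ij}\le\frac{2\delta}{A\sqrt{N_{ij}}} .
\end{equation}
This is trivial when $ij=0$. Otherwise let $\rho:=\rho_{i-1,j}+\rho_{i,j-1}$, so that $\rho\le4\delta/(A\sqrt{QN_{ij}})$ by induction. In a frame of type $(i,j)$, the quantities $w_\Omega,\mu,\nu$ agree with their counterparts for $X$ up to factors $e^{\pm2\rho}$. By \eqref{eq:tv}--\eqref{eq:norms} and the stability of the test functions,
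\begin{equation}\label{eq:g}
|g_R|,|g_R^X|\le O(L),\qquad
g_R^X-g_R=\frac{e(\chi_\sigma\otimes\chi_\tau)}{\sqrt{n_R}}+O(L\rho),\qquad
|e(\chi_\sigma\otimes\chi_\tau)|\le O(\delta).
\end{equation}
Moreover $|\varphi_R^X-\varphi_R|\le2L^{1/8}|g_R^X-g_R|$ and $n_R\ge A^2N_{ij}$. From~\eqref{eq:weights} we obtain
\[
\rho_{ij}\le O(\rho)+O(\theta\ell^2L^{1/4})\Big(L\rho+\frac\delta{A\sqrt{N_{ij}}}\Big)\le L\rho+\frac\delta{A\sqrt{N_{ij}}} .
\]
Since $4L\le\sqrt Q$, this proves~\eqref{eq:rho}. In particular $\rho$ is polynomially small in $n$, which gives the claim about $\sig$. Using $n|\Omega|=Q^2N_{ij}$, we also get
\begin{equation}\label{eq:eta}
\rho\sqrt{n_R}\le\frac{\rho\sqrt{n|\Omega|}}A\le\frac{4\delta\sqrt b}A\le O(L^{-17}),\qquad |g_R^X-g_R|\le O\Big(\frac\delta{\sqrt{n_R}}\Big).
\end{equation}

Next we integrate the error against the weights. On a frame of type $(i,j)$, the mixed difference $w_{ij}-w_{i-1,j}-w_{i,j-1}+w_{i-1,j-1}$ equals $w_\Omega\big((\mu-\lambda_I)\otimes(\nu-\lambda_J)+(\mu\otimes\nu)\Delta_\Omega\big)$. These differences add up to $w_{rr}-1$, whose $L^1$ norm is at most $2$. Integrating $e([0,x]\times[0,y])$ against their sum gives
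\begin{equation}\label{eq:dual}
\sum_\Omega w_\Omega\,e(\psi_I\otimes\psi_J)+\theta\sum_Rw_R\,\varphi_R\,e(\psi_\sigma\otimes\psi_\tau)\le2\|e\|_\square .
\end{equation}
We compare the left side with $F(X)-F(G)$ term by term. By~\eqref{eq:mass}, errors of $O(L^{-3}w_\Omega)$ per frame and $O(L^{-3}w_R)$ per rectangle add up to $o(1)$. We call such errors \emph{negligible}.

The means removed by centering are at most $1/A$ in absolute value. So by~\eqref{eq:tv}, with negligible error we may replace $\psi_I\otimes\psi_J$ by $\psi_I^\circ\otimes\psi_J^\circ$, and $\psi_\sigma\otimes\psi_\tau$ by $\omega_R+\chi_\sigma\otimes\chi_\tau$. Three kinds of terms remain, one for each sum in $F$.

\emph{First sum.} In $w_\Omega X(\psi_I^\circ\otimes\psi_J^\circ)$, replace the weight and the test functions by those built from $X$. By \eqref{eq:star} and \eqref{eq:norms}, the change is $O(w_\Omega L\rho\sqrt{n|\Omega|}/A)$. This is negligible by~\eqref{eq:eta}.

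\emph{Second sum.} Make the same replacement in $w_R\varphi_RX(\omega_R)$. Changing $w_R$ and $\omega_R$ costs $O(w_RL^{5/4}\rho\sqrt{n_R})$. Since $|X(\omega_R)|\le O(L\sqrt{n_R/A})$, changing $\varphi_R$ costs $O(w_RL^{9/8}\delta/\sqrt A)$. Both are negligible.

\emph{Third sum.} Replacing $\varphi_R$ by $g_R^2$ in the terms $\theta w_R\varphi_Re(\chi_\sigma\otimes\chi_\tau)$ costs $O(\delta)\cdot\exc(G)$ in total. By \eqref{eq:g} and \eqref{eq:eta},
\[
g_R^2\,e(\chi_\sigma\otimes\chi_\tau)=\frac{\sqrt{n_R}}3\big((g_R^X)^3-g_R^3\big)+O\big(L^3\rho\sqrt{n_R}+L\delta^2/\sqrt{n_R}\big).
\]
Replacing $w_R$ by $w_R^X$ in front of $(g_R^X)^3$ costs another $O(w_RL^3\rho\sqrt{n_R})$. These errors are again negligible.

The left side of~\eqref{eq:dual} is therefore $F(X)-F(G)+O(\delta)\cdot\exc(G)+o(1)$, as required.
\end{proof}

\subsection{Evaluating the Statistic}

For the field $\xi$ under consideration, let $\mathcal F_{ij}$ be generated by its values on the $(i,j)$-cells, and let $\mathcal G_{ij}:=\mathcal F_{i-1,j}\vee\mathcal F_{i,j-1}$. In a frame of type $(i,j)$, the quantities $w_\Omega,\mu,\nu$ are $\mathcal G_{ij}$-measurable, and $g_R$ is $\mathcal F_{ij}$-measurable. A \emph{strip} is one of the $N_0$ sets $I\times[0,1]$ with $I\in\I_0$. It contains at most $N_0m$ frames and rectangles of each type, each of weight at most $N_0^{-2}$.

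\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
The functions $\psi_I^\circ\otimes\psi_J^\circ$ and $\chi_\sigma\otimes\chi_\tau$ have integral zero on all $(i-1,j)$-cells and all $(i,j-1)$-cells. Also, $\Pi$ preserves the space of functions that are constant on the cells of a given grid. Hence, given $\mathcal G_{ij}$, the values of $G$ on these two functions are centered Gaussians, and $g_R$ has variance at most $1$. In the same way $G(\omega_R)$ is centered given $\mathcal F_{ij}$. Therefore
\[
\E F(G)=0,\qquad\E\,\exc(G)\le O\big(L^2e^{-L^{1/4}/4}\big),\qquad\E[\varphi_R^2\mid\mathcal G_{ij}]\le3 .
\]

To bound $\sig(G)$, consider the entropies $H_{ij}:=\int w_{ij}\log w_{ij}$. By property (a), the inequality $\log(1+\Delta)\le\Delta$, and orthogonality of the $h_\sigma\otimes h_\tau$ in $L^2(\mu\otimes\nu)$,
\begin{align*}
H_{ij}-H_{i-1,j}-H_{i,j-1}+H_{i-1,j-1}
&=\sum_\Omega w_\Omega\int(1+\Delta_\Omega)\log(1+\Delta_\Omega)\,\mu\otimes\nu\\
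&\le\theta^2\sum_Rw_R\,\varphi_R^2,
\end{align*}
where the sums are over type $(i,j)$. The right side has expectation at most $3\theta^2\ell^2$. Write $\KL(\mu):=\int\mu\log(\mu/\lambda_I)$. Summing over the second index gives, for each type,
\begin{equation}\label{eq:kl}
\E\sum_\Omega w_\Omega\,\KL(\mu)=\E[H_{i,j-1}-H_{i-1,j-1}]\le3r\theta^2\ell^2=\ell/300 .
\end{equation}
The same bound holds for $\nu$.

Call $\sigma$ \emph{balanced} if $p_\sigma\in[\frac14,\frac34]$. Every leaf is balanced. The chain rule and Pinsker's inequality give $\KL(\mu)\ge2\sum_\sigma\mu(\sigma)(p_\sigma-\frac12)^2$, so the masses of the unbalanced nodes add up to at most $8\KL(\mu)$. A balanced node has $\mu(\sigma)\le4\mu(\sigma^+)$. So the nodes for which $\sigma$ or $\sigma^+$ is unbalanced have total mass at most $40\KL(\mu)$.

For every other node, $\psi_\sigma\ge(1-p_\sigma)p_\sigma p_{\sigma^+}\ge3/64$ on the left half of $\sigma^+$. Thus $s_\sigma\ge c_0$ for a constant $c_0>0$, and
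\[
\Big(\sum_\sigma\mu(\sigma)s_\sigma\Big)\Big(\sum_\tau\nu(\tau)s_\tau\Big)\ge c_0^2\,\ell\,\big(\ell-40\KL(\mu)-40\KL(\nu)\big).
\]
By~\eqref{eq:kl}, $\E\,\sig(G)\ge\frac12c_0^2\theta r^2\ell^2$, which is of order $L^{3/2}$.

It remains to prove concentration. The contribution of a strip to $F$, $\sig$ or $\exc$ is determined by the values of $G$ on functions of integral zero supported in that strip. These contributions are independent for different strips. Each term has $L^2$ norm $O(mN_0^{-2})$, so each contribution has $L^2$ norm $O(r^2m^2/N_0)$. The three statistics therefore have variance $O(r^4m^4/N_0)\le n^{-0.41}$. By Chebyshev's inequality they lie within $n^{-0.05}$ of their means, except with probability $O(n^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
We need three facts, which hold in both models.
\begin{itemize}
\item[(i)] Given $\mathcal F_{ij}$ or $\mathcal G_{ij}$, the point sets in different strips are independent.
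\item[(ii)] Given $\mathcal F_{ij}$, the mean of $X$ has constant density on each $(i,j)$-cell. In the sequential model this holds because the $U_k$ with $Z_k$ in a fixed interval of $\I_i$ are exchangeable.
\item[(iii)] Label each of the $N$ points of a frame of type $(i,j)$ by its interval in $\I_i$ and its interval in $\I_j$. Given $\mathcal G_{ij}$, the two multisets of labels are fixed, and the counts of the $(i,j)$-cells are those of a uniformly random matching between them. Indeed, both laws give a feasible table $(N_c)$ probability proportional to $1/\prod_cN_c!$.
\end{itemize}

Fix a type $(i,j)$ and suppose that every $(0,0)$-cell has at most $2m$ points. This event is $\mathcal G_{ij}$-measurable and contains $\Ev$. Then each term of $F(X)$ is $O(m^3N_0^{-2})$. By (i), the part of type $(i,j)$ of each sum in $F(X)$ has conditional variance $O(m^8/N_0)\le n^{-0.41}$. Here we condition on $\mathcal G_{ij}$ for the first and third sums, and on $\mathcal F_{ij}$ for the second. Except with probability $O(n^{-1/4})$, all $3r^2$ parts are within $n^{-0.05}$ of their conditional means. The second sum has conditional mean zero by (ii). We compute the other two on $\Ev$.

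Let $a$ and $a'$ be functions of mean zero on $I$ and $J$, constant on the intervals of $\I_i$ and $\I_j$ respectively. Let $\alpha_1$ be the mean of $a$ over the $N$ points of $\Omega$, and let $\alpha_2,\alpha_3$ be its central moments over these points. Define $\alpha_k'$ in the same way. By (iii), the variable $Y:=X(a\otimes a')$ has conditional mean, variance and third central moment
\begin{equation}\label{eq:moments}
N\alpha_1\alpha_1',\qquad\frac{N^2}{N-1}\,\alpha_2\alpha_2',\qquad\frac{N^3}{(N-1)(N-2)}\,\alpha_3\alpha_3' .
\end{equation}
For the last formula, group the triples of points by their number of distinct members. This gives $N^2\alpha_3\alpha_3'\big(\frac1N+\frac3{N(N-1)}+\frac4{N(N-1)(N-2)}\big)$.

On $\Ev$ we have $N=(1+O(n^{-1/300}))\,n|\Omega|$. For the first sum, (ii) lets us take $a=(\bar\psi_I)^\circ$ and $a'=(\bar\psi_J)^\circ$. For the third sum, take $a=\chi_\sigma$ and $a'=\chi_\tau$. In both cases \eqref{eq:star} and \eqref{eq:norms} give
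\[
\E[Y\mid\mathcal G_{ij}]=\frac{X(a\otimes\one_J)\,X(\one_I\otimes a')}N=O(L^2/A).
\]
By~\eqref{eq:mass}, the conditional means in the first sum add up to $o(1)$.

In the third sum, \eqref{eq:star} shows that the averages of $a,a^2,a^3$ over the points agree with their averages over $I$ up to $O(L/\sqrt N)\le O(n^{-1/300})$. Recall that $|\sigma|/|I|\ge1/Q$, that $a=\psi_\sigma+O(1/A)$ on $\sigma$, and that $|a|\le|\sigma|/|I|\le1/A$ on $I\setminus\sigma$. Hence
\[
\alpha_2=O\Big(\frac{|\sigma|}{|I|}\Big),\qquad\alpha_3=\frac{|\sigma|}{|I|}\big(s_\sigma+O(1/A)\big),
\]
and similarly for $a'$. Substituting into~\eqref{eq:moments} yields
\[
\E\big[\sqrt{n_R}\,g_R^3\mid\mathcal G_{ij}\big]=\frac{\E[Y^3\mid\mathcal G_{ij}]}{n_R}=s_\sigma s_\tau+O(L^2/A).
\]
So the conditional means in the third sum add up to $\frac13\sig(X)+o(1)$.
\end{proof}

The constants in our two bounds are far apart. We expect that the optimal error has a sharp threshold.

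\begin{conjecture}
The infimum of $\E[\err_n]$ over all couplings is $(c_*+o(1))\log^{3/2}n$ for some constant $c_*>0$.
\end{conjecture}

\end{document}
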